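\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Optimal-order accuracy of multiscale half-sampling\\ for simultaneous confidence intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study simultaneous confidence intervals for the mean of $n$ independent observations in dimension $d$, where $d$ may be far larger than $n$. Up to logarithms, the known coverage error of the bootstrap is $n^{-1/2}$, and a double bootstrap reaches $n^{-1}$ for smooth distributions with nonsingular covariance. We determine the best possible order among intervals that stay close to those one would use if the covariance were known. Under a moment of order $p>2$, it is $n^{-(p-2)/2}$ for one-sided intervals and $n^{-(p-2)}$ for two-sided intervals, up to powers of $\log d$. One procedure attains these orders for all $p$ at once, so its error decays faster than any power of $n$ for light-tailed data. The covariance may be singular and the distribution may be lattice. The method loosely resembles the multiscale bootstrap, which removes bias by passing to a negative scale. We give a few observations negative weights of several sizes, so that the odd cumulants of a weighted mean cancel, and then calibrate by balanced half-samples. The intervals include a small random jitter, which is not needed in dimension one.
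\end{abstract}

\section{Introduction}\label{sec:intro}

Our aim is to cover all coordinates of $\mu=E(X)\in\R^d$ with probability as close as possible to a given $1-\alpha\in(0,1)$, using independent copies $X_1,\dots,X_n$ of $X$. Let $\Sigma$ be the covariance of $X$ and let $Z\sim N_d(0,\Sigma)$. If $\Sigma$ were known, we would use the \emph{oracle intervals}
\[
 [\bar X_j-z/\sqrt n,\ \infty)\qquad\text{or}\qquad[\bar X_j-z/\sqrt n,\ \bar X_j+z/\sqrt n],\qquad j=1,\dots,d .
\]
We write $\nu=1$ for the one-sided case and $\nu=2$ for the two-sided case. Here $z$ is the $1-\alpha$ quantile of $M(Z)$, with $M(x)=\max_jx_j$ for $\nu=1$ and $M(x)=\|x\|_\infty$ for $\nu=2$. The \emph{coverage error} of a product $\cC$ of such intervals is
\[
 \mathrm{err}(\cC)=|P(\mu\in\cC)-(1-\alpha)|.
\]

A coin toss between $\R^d$ and the empty set has no coverage error, so the intervals must also be informative. Put $g=E\|Z\|_\infty$, which has the same order as $z$ in the two-sided case. We call $\cC$ \emph{$\epsilon$-efficient} if, with probability at least $1-\epsilon$, all its finite endpoints lie within $\epsilon g/\sqrt n$ of the oracle endpoints. We ask how small the error of an $\epsilon$-efficient procedure can be over the class $\cP=\cP(p,B,d)$ of distributions with
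\[
 \max_j\Sigma_{jj}\ge1,\qquad E\|X-\mu\|_\infty^p\le B\qquad(p>2).
\]

A simple example is a vector of $d$ standardized binary variables. The coordinates are skewed, they take values in lattices, and some may nearly coincide. Each of these features obstructs the usual theory of higher-order accuracy.

For fixed $d$, each iteration of the bootstrap improves the order of the error, given Cram\'er's condition and sufficiently many moments; see Beran (1987) and Hall (1992). For $d=1$, Hall and Jing (1995) found limits to the accuracy over moment classes. They showed that the normal approximation attains the limit under three moments, and that an empirical Edgeworth correction attains it for smooth distributions under four, with extensions to higher orders.

The theory for $d\gg n$ began with Chernozhukov, Chetverikov and Kato (2013), and was improved by Deng and Zhang (2020) and Chernozhukov et al.\ (2022), among others. The rate $n^{-1/2}$, up to logarithms, has recently been reached for general $\Sigma$ by Chernozhukov et al.\ (2026) and Lopes and Masini (2026). This is the limit of Gaussian approximation. Koike (2024) went beyond it by showing that a double wild bootstrap has error $n^{-1}$, up to logarithms, when $X$ has a Stein kernel and $\Sigma$ is nondegenerate. To our knowledge, it has remained open whether higher orders are possible for $d\gg n$, and where the limit lies.

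We answer both questions. Fix $p>2$, $B>E|N(0,1)|^p$ and a small $\epsilon>0$, and let $d$ be at most a fixed power of $n$. For large $n$,
\begin{equation}\label{eq:main}
 c\,n^{-\nu(p-2)/2}\ \le\ \inf_{\cC}\ \sup_{\cP}\ \mathrm{err}(\cC)\ \le\ C\,n^{-\nu(p-2)/2}(\log 2d)^{\nu p}.
\end{equation}
The infimum is over all procedures, possibly randomized, that are $\epsilon$-efficient throughout $\cP$. For instance, six moments give $n^{-2}$ for one-sided and $n^{-4}$ for two-sided intervals. The one-sided exponent for smooth distributions in $d=1$ should be credited to Hall and Jing. The two-sided exponent appears to be new for general $p$ even there.

Our use of several scales is loosely inspired by the \emph{multiscale bootstrap}, as developed in Shimodaira (2014). There, the bias of a bootstrap probability obeys a scaling law in $n/m$, where $m$ is the resample size. It is removed by evaluating this law at the negative value $m=-n$, without computing the curvature that causes it. In our problem the bias comes from the odd cumulants of $X$, which also obey a scaling law and change sign at negative scales. We combine several scales, some negative, so that these cumulants cancel without being estimated. The resulting means are nearly symmetric, and the half-sample method of Hartigan (1969) is exact under symmetry. We call the procedure \emph{multiscale half-sampling}.

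We review conventional procedures in Section~\ref{sec:conv} and define the new one in Section~\ref{sec:method}. After preparing tools in Section~\ref{sec:tools}, we obtain (\ref{eq:main}) in Section~\ref{sec:asym}. Proofs are collected in the Appendix.

\section{Conventional procedures}\label{sec:conv}

The wild bootstrap imitates $\sqrt n(\bar X-\mu)$ by $n^{-1/2}\sum e_i(X_i-\bar X)$, with multipliers of mean zero and variance one. Reproducing the third and fourth moments of the summands would need $E(e^3)=E(e^4)=1$. This is impossible, because $E(e^4)\ge1+E(e^3)^2$. The double bootstrap avoids this obstacle, but its analysis needs Edgeworth expansions. For binary data these contain an oscillating term of order $n^{-1/2}$, which appears in the coverage of intervals based on the count (Brown, Cai and DasGupta, 2002).

Balanced half-samples work differently. They go back to McCarthy (1969) and Hartigan (1969); see Canay, Romano and Shaikh (2017) for approximate symmetry, and Koning and Hemerik (2024) for orthogonal groups of signs. Let $N=2^H\ge1/\min(\alpha,1-\alpha)$. Form $N$ disjoint blocks of observations, indexed by $l\in\{0,1\}^H$, and compute an estimate $Y_l$ of $\mu$ in each. With $\chi_b(l)=(-1)^{b\cdot l}$ for $b\in\{0,1\}^H$, put
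\[
 \hat\mu=\frac1N\sum_lY_l,\qquad V_l=\frac{\sqrt n}{N}(Y_l-\mu),\qquad R_b=\sum_l\chi_b(l)V_l .
\]
Then $R_0=\sqrt n(\hat\mu-\mu)$. The replicates $R_b$ with $b\ne0$ do not involve $\mu$.

Let $T$ be a real function on $\R^d$, possibly random, and let $T_b$ be independent copies of it. Let $K$ be a random rounding of $(1-\alpha)N$ to an adjacent integer, with $E(K)=(1-\alpha)N$. These are independent of each other and of the data. Let $\hat t$ be the $K$-th smallest of the values $T_b(R_b)$, $b\ne0$, and define
\begin{equation}\label{eq:region}
 \cC=\{\theta\in\R^d: T_0(\sqrt n(\hat\mu-\theta))\le\hat t\,\}.
\end{equation}
The following is a version of Hartigan's theorem.

\begin{lemm}[Exactness under symmetry]\label{lem:exact}
If the $V_l$ are independent and symmetric about zero, and the $N$ values $T_b(R_b)$ are almost surely distinct, then $P(T_0(R_0)\le\hat t\,)=1-\alpha$.
\end{lemm}

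Ordinary block means have skewness of order $n^{-1/2}$, so a better choice of $Y_l$ is needed.

\section{Multiscale half-sampling}\label{sec:method}

\subsection{Scaling law of the cumulants}

For $2\le r\le p$, the $r$-th cumulant tensor of a weighted sum satisfies
\begin{equation}\label{eq:scaling}
 \mathrm{cum}_r\Bigl(\sum_iw_i(X_i-\mu)\Bigr)=\Bigl(\sum_iw_i^r\Bigr)\,\mathrm{cum}_r(X).
\end{equation}
Take $q$ observations at scale $1$ and one at scale $-q^{1/3}$. The third cumulant then vanishes for every distribution in every dimension. The cost is small for large $q$, because the negative weight adds only $q^{2/3}$ to the sum of squares. It is shown in Table~\ref{tab}.

\begin{table}[htb]
\centering
\caption{Variance of the weighted mean relative to the ordinary mean, $(q+1)(q+q^{2/3})/(q-q^{1/3})^2$, when the third cumulant is cancelled.}\label{tab}
\begin{tabular}{lccccc}
\hline
$q$ & 8 & 27 & 125 & $10^3$ & $10^6$\\
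negative weight & $-2$ & $-3$ & $-5$ & $-10$ & $-100$\\
variance ratio & 3.00 & 1.75 & 1.31 & 1.12 & 1.01\\
\hline
\end{tabular}
\end{table}

Power sums multiply under Kronecker products, so the device can be repeated for $r=5,7,\dots$. The same algebra gives the composition methods with negative time steps of Suzuki (1990) and Yoshida (1990). Klartag and Sodin (2012) used weights with a small cubic sum and no arithmetic structure to obtain normal approximation with error $O(n^{-1})$. Normal approximation stops there, since $\sum w_i^4>0$. Lemma~\ref{lem:exact} asks only for symmetry, so the even cumulants can be left alone.

\subsection{Multiscale weights}

Fix an integer $q\ge8$. For $j\ge1$, put $q_j=qj^2$ and
\[
 \xi_j=\bigl(1,\dots,1,-q_j^{1/(2j+1)}\bigr)\in\R^{q_j+1},\qquad a^{(k)}=\xi_k\otimes\cdots\otimes\xi_1 .
\]
The vector $a^{(k)}$ has length $\ell_k=\prod_{j\le k}(q_j+1)$. Given $n$, take the largest $k$ with $\ell_k\le\sqrt n$, and put $L=\lfloor n/(N\ell_k)\rfloor$ and $J=\lceil\log^2n\rceil$. Let $u_1,u_2,\dots$ run periodically through $1+2^{-1},\dots,1+2^{-J}$. Our weights are
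\[
 w=(u_1a^{(k)},\dots,u_La^{(k)})\in\R^m,\qquad m=L\ell_k .
\]
The factors $u_i$ break lattice structure, and matter only in Theorem~\ref{thm:nojitter}. Block $l$ consists of $m$ observations $X_{l,1},\dots,X_{l,m}$, which leaves at most $N\sqrt n$ observations unused. We set
\[
 Y_l=\frac{\sum_iw_iX_{l,i}}{\sum_iw_i},\qquad\text{so that}\qquad
 V_l=\sum_{i=1}^mc_i(X_{l,i}-\mu),\quad c_i=\frac{\sqrt n\,w_i}{N\sum_hw_h}.
\]
Each $R_b$ has covariance $\rho^2\Sigma$, where $\rho^2=N\sum_ic_i^2$. Throughout, $q$ and $N$ stay fixed as $n\to\infty$.

\begin{lemm}[Properties of the weights]\label{lem:weights}
Fix $p>2$ and an integer $s\ge1$. For large $n$:
\begin{enumerate}
\item[(a)] $w$ splits into segments of length $\ell_s$, and in each segment $\sum w_i^r=0$ for $r=3,5,\dots,2s+1$;
\item[(b)] $N\sum_i|c_i|^p\le C(p,q)\,n^{1-p/2}$;
\item[(c)] $1\le\rho^2\le1+C_0q^{-1/3}+o(1)$, with an absolute constant $C_0$;
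\item[(d)] at least three quarters of the entries of $a^{(k)}$ equal $1$.
\end{enumerate}
\end{lemm}

\subsection{Simultaneous intervals}

Let $\Gamma_j,\Gamma_j'$ be independent Gumbel variables, with distribution function $\exp(-e^{-t})$. For a \emph{jitter size} $\sigma\ge0$, we use
\begin{equation}\label{eq:T}
 T(x)=\begin{cases}\max_j\,(x_j+\sigma\Gamma_j),&\nu=1,\\
 \max_j\max(x_j+\sigma\Gamma_j,\,-x_j+\sigma\Gamma'_j),&\nu=2.\end{cases}
\end{equation}
For $\nu=2$, the region (\ref{eq:region}) is the product of the intervals
\[
 \Bigl[\hat\mu_j-\frac{\hat t-\sigma\Gamma_j}{\sqrt n},\ \ \hat\mu_j+\frac{\hat t-\sigma\Gamma'_j}{\sqrt n}\Bigr],
\]
where the Gumbel variables are those of $T_0$. For $\nu=1$, the upper endpoints are $\infty$. The computation takes $O(nd)$ operations and does not use $p$ or $B$.

\section{Symmetry and smoothness}\label{sec:tools}

This section contains three tools that do not depend on the particular weights. We write $D_v$ for the derivative in direction $v$. For a function $h$ on a finite-dimensional normed space, $|h|_r$ is the supremum of $|D_{v_1}\cdots D_{v_r}h(x)|$ over all $x$ and all $\|v_i\|\le1$.

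\subsection{Flipping signs}

The first tool is Lindeberg's replacement argument, with the symmetrized summands as the target. Zhilova (2020) used matching of higher moments in a similar way to compare two sums.

\begin{lemm}\label{lem:flip}
Let $p>2$ and $s=\lceil p\rceil-1$. Let $U_1,\dots,U_G$, $G\ge2$, be independent random vectors whose moment tensors of odd order at most $s$ vanish, and put $\Lambda=\sum_iE\|U_i\|^p<\infty$. Let $f$ be bounded and measurable. Assume that, for all $i\ne j$ and all signs $e_h=\pm1$, the function
\[
 \tilde f(x)=Ef\Bigl(x+\sum_{h\ne i,j}e_hU_h\Bigr)
\]
is smooth with $|\tilde f|_r\le A$ for $1\le r\le2s+2$. Then, for independent fair signs $\varepsilon_i$,
\[
 \Bigl|Ef\Bigl(\sum U_i\Bigr)-Ef\Bigl(\sum\varepsilon_iU_i\Bigr)\Bigr|\le A\Lambda .
\]
If $f$ is even, the left side is also at most $A\Lambda^2$.
\end{lemm}

The assumption on $\tilde f$ holds whenever $f$ itself satisfies the derivative bounds.

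\subsection{Smooth statistics}

Let $\kappa_x$ be the distribution of $T(x)$. We say that $T$ is \emph{smooth for a norm} $\|\cdot\|$ if each $\kappa_x$ has no atoms, and $x\mapsto\kappa_x$ is infinitely differentiable in total variation with
\begin{equation}\label{eq:smooth}
 \|D_{v_1}\cdots D_{v_r}\kappa_x\|_{\mathrm{TV}}\le A_r\|v_1\|\cdots\|v_r\|,\qquad r\ge1 .
\end{equation}
We say that $T$ is \emph{even} if $\kappa_x=\kappa_{-x}$. Part (a) below rests on the soft maximum, as used by Chatterjee (2005) and Chernozhukov, Chetverikov and Kato (2013).

\begin{lemm}\label{lem:smooth}
Let $\sigma>0$. In both of the following cases, $A_r$ depends only on $r$.
\begin{enumerate}
\item[(a)] The statistic (\ref{eq:T}) is smooth for $\|v\|_\infty/\sigma$, and it is even for $\nu=2$.
\item[(b)] Let $\zeta\sim N_d(0,I)$, and let $t$ be a Borel function whose level sets have Lebesgue measure zero. Then $T(x)=t(x+\sigma\zeta)$ is smooth for $\|v\|_2/\sigma$.
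\end{enumerate}
\end{lemm}

\subsection{A rough Gaussian approximation}

Gaussian approximation is needed only for efficiency. Here $d$ and the distribution of $X$ may depend on $n$. For a fixed $p_0\in(2,3]$, put
\[
 \omega_n=n^{1-p_0/2}(\log2d)^{p_0-1}\,E\|X-\mu\|_\infty^{p_0}/g^{p_0}.
\]

\begin{lemm}\label{lem:gauss}
Let $S=\sum y_i(X_i-\mu)$ and $S'=\sum y_i'(X_i-\mu)$, with real coefficients satisfying $\sum(|y_i|^{p_0}+|y_i'|^{p_0})=O(n^{1-p_0/2})$. Let $(W,W')$ be centered Gaussian with the covariance of $(S,S')$. If $\omega_n\to0$, then for either choice of $M$,
\[
 E\Psi\bigl(M(S)/g,M(S')/g\bigr)-E\Psi\bigl(M(W)/g,M(W')/g\bigr)\to0,
\]
uniformly over $\Psi$ whose derivatives of orders $0$ to $3$ are bounded by a given constant.
\end{lemm}

\section{Asymptotic analysis of multiscale half-sampling}\label{sec:asym}

\subsection{Accuracy}

\begin{theo}[Coverage error]\label{thm:cover}
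Let $p>2$, and let $T$ be smooth for $\|\cdot\|$. For $n\ge n_0(p,q,N)$, the region (\ref{eq:region}) with multiscale weights satisfies
\[
 \mathrm{err}(\cC)\le C\,n^{1-p/2}E\|X-\mu\|^p .
\]
If $T$ is even, then also $\mathrm{err}(\cC)\le C(n^{1-p/2}E\|X-\mu\|^p)^2$. Here $C$ depends only on $p,q,N$ and the constants in (\ref{eq:smooth}). In particular, the intervals given by (\ref{eq:T}) with $\sigma>0$ satisfy, for every $d$ and every distribution,
\begin{equation}\label{eq:cover}
 \mathrm{err}(\cC)\le C(p,q,N)\Bigl(\frac{E\|X-\mu\|_\infty^p}{\sigma^p\,n^{(p-2)/2}}\Bigr)^{\nu}.
\end{equation}
\end{theo}

The squaring for two-sided intervals parallels the result of Kuchibhotla, Balakrishnan and Wasserman (2024), whose hull intervals have an error quadratic in the median bias.

If $\|X-\mu\|_\infty$ is bounded by a constant, (\ref{eq:cover}) is $O((n(\sigma\sqrt n)^{-p})^\nu)$ for every $p$. A jitter of size $\sigma=n^{-1/2+\delta}$, with any $\delta>0$, then makes the error smaller than every power of $n$. Lemma~\ref{lem:smooth}(b) gives the same accuracy for regions of general shape when $d\le n^{1-\delta}$, $\sigma$ is fixed, and the coordinates have uniformly bounded moments of each order, since $E\|X-\mu\|_2^p=O(d^{p/2})$.

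The bound also extends to stationary series that are absolutely regular with geometrically decaying coefficients. Take sums over stretches of length $\ell=\lceil\log^3n\rceil$, separated by gaps of length $\lceil\log^2n\rceil$, and divide them by $\sqrt\ell$. Their joint law is within $O(ne^{-c\log^2n})$ in total variation of the product of its marginals (Yu, 1994). They have mean $\sqrt\ell\,\mu$ and centered $p$-th moment at most $\ell^{p/2}E\|X-\mu\|_\infty^p$. Applying the procedure to them gives (\ref{eq:cover}) with an extra factor $O(\ell^{\nu(p-1)})$ and this negligible additive term.

\subsection{Efficiency}

\begin{theo}[Closeness to the oracle intervals]\label{thm:eff}
Given $\alpha,\epsilon\in(0,1)$, there are $q$, $N$ and $\eta>0$ with the following property. Along any sequence of dimensions and distributions with $\omega_n\to0$, and for $0\le\sigma\le\eta g/\log2d$, the intervals given by (\ref{eq:T}) are $\epsilon$-efficient for all large $n$.
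\end{theo}

On $\cP$ we have $g\ge\sqrt{2/\pi}$, so we may take $\sigma=\eta/(2\log2d)$. If $d$ is at most a power of $n$, then $\omega_n\to0$ uniformly on $\cP$, with $p_0=\min(p,3)$. Theorems~\ref{thm:cover} and~\ref{thm:eff} therefore give the upper bound in (\ref{eq:main}).

Much larger dimensions are possible. Suppose that $\|X-\mu\|_\infty$ is bounded and that $g\ge c\sqrt{\log2d}$ for a known $c>0$. By Sudakov's inequality, the latter holds for unit variances and correlations bounded away from one. Take $\sigma=\eta c/\sqrt{\log2d}$. Then $\omega_n=O(\sqrt{\log(2d)/n})$ for $p_0=3$, and the bracket in (\ref{eq:cover}) is $O(n(\log(2d)/n)^{p/2})$. The intervals are thus $\epsilon$-efficient and accurate to all orders when $\log d\le n^{1-\delta}$. By comparison, Gaussian approximation of the coverage probability needs $\log^3d=o(n)$ in general (Fang and Koike, 2021).

\subsection{Accuracy without randomization}

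In dimension one, the factors $u_i$ supply enough smoothness. Unequal weights were used against lattice effects by Klartag and Sodin (2012), and for binomial intervals by Decrouez and Hall (2014).

\begin{theo}[Coverage error without jitter]\label{thm:nojitter}
Let $d=1$ and $\sigma=0$, and let $(1-\alpha)N$ be an integer, so that $\cC$ is a deterministic function of $(X_1,\dots,X_n)$. If $\Sigma>0$ and $E|X-\mu|^p\le B\,\Sigma^{p/2}$ for some $p>2$, then
\[
 \mathrm{err}(\cC)\le C\,n^{-\nu(p-2)/2}\qquad(n\ge n_0),
\]
where $C$ and $n_0$ depend only on $p,q,N,B$.
\end{theo}

No Cram\'er condition is assumed. For binary data this does not contradict the oscillation mentioned in Section~\ref{sec:conv}, because our interval depends on the order of the observations.

\subsection{Optimality}

\begin{theo}[Limit of accuracy]\label{thm:lower}
Let $p>2$ and $B>E|N(0,1)|^p$. There are $\epsilon,c>0$ and $n_0$, depending only on $\alpha,p,B$, such that the following holds for all $n\ge n_0$ and all $d$. Let $\cC$ be any procedure, possibly randomized, that is $\epsilon$-efficient when all coordinates of $X$ equal one standard normal variable. Then
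\[
 \sup_{\cP}\mathrm{err}(\cC)\ge c\,n^{-\nu(p-2)/2}.
\]
\end{theo}

This completes (\ref{eq:main}). The two bounds match up to constants for fixed $d$, but we do not claim that the power of $\log d$ is sharp. The constants grow quickly with $p$ and $1/\epsilon$, so the results concern orders of accuracy rather than small samples. They also leave open the accuracy of the ordinary iterated bootstrap, centered at $\bar X$, when $d\gg n$.

\appendix
\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:exact}]
Fix $b'$. Replacing each $V_l$ by $\chi_{b'}(l)V_l$ preserves the joint law and turns $R_b$ into $R_{b+b'}$, with addition modulo two. The law of $(T_b(R_b))_b$ is therefore invariant under shifts of the index, and all $N$ ranks have the same distribution. They form a permutation of $1,\dots,N$, so each is uniform. The event $T_0(R_0)\le\hat t$ says that the rank of $T_0(R_0)$ is at most $K$. Its probability is $E(K)/N=1-\alpha$.
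\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
For large $n$ we have $k\ge s$, and $w$ is a concatenation of multiples of $a^{(s)}$. The $r$-th power sum of $a^{(s)}$ is the product of those of $\xi_1,\dots,\xi_s$. For $r=2j+1$, the $j$-th factor is $q_j-q_j=0$. This proves (a).

Write $a=a^{(k)}$, and let $\av{\cdot}$ denote the average of the entries. Averages also factor, so
\[
 \av{a}\ge\prod_{j\ge1}\bigl(1-2q_j^{-2/3}\bigr)\ge\exp(-Cq^{-2/3}),\qquad
 \av{|a|^r}\le\prod_{j\ge1}\bigl(1+q_j^{\,r/(2j+1)-1}\bigr).
\]
Here we used $2q_j^{-2/3}\le1/2$. For $r=p$ the last product converges, since the exponent is at most $-2/3$ once $2j+1\ge3p$. For $r=2$ the exponent is $-1/3$ at $j=1$ and at most $-3/5$ afterwards, so $\av{a^2}\le\exp(Cq^{-1/3})$.

We have $1\le u_i\le3/2$ and $Nm/n\to1$. Hence $|c_i|\le C|w_i|/\sqrt n$, which gives (b). Also $\av{u}\to1$ and $\av{u^2}\to1$, and
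\[
 \rho^2=\frac{n}{Nm}\,\frac{\av{u^2}\av{a^2}}{\av{u}^2\av{a}^2},
\]
which gives (c). Finally, the proportion of ones in $a$ is at least $1-\sum_j1/(8j^2)>3/4$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flip}]
Define the commuting operators
\[
 P_ih(x)=Eh(x+U_i),\qquad S_ih(x)=Eh(x+\varepsilon_iU_i),\qquad O_i=P_i-S_i .
\]
Then $O_ih(x)=\frac12E[h(x+U_i)-h(x-U_i)]$. Expand $h$ at $x$ to degree $s$. The even terms cancel, and the odd terms have mean zero. Since $2\le s<p\le s+1$, the remainder at displacement $u$ is at most
\[
 \min\Bigl(\frac{2|h|_s\|u\|^s}{s!},\ \frac{|h|_{s+1}\|u\|^{s+1}}{(s+1)!}\Bigr)\le\max(|h|_s,|h|_{s+1})\,\|u\|^p .
\]
As $O_i$ commutes with differentiation, it follows that
\begin{equation}\label{eq:odd}
 |O_ih|_r\le\max(|h|_{r+s},|h|_{r+s+1})\,E\|U_i\|^p,\qquad r\ge0 .
\end{equation}
Telescoping once, and then again, gives
\begin{align}
 \prod_iP_i-\prod_iS_i&=\sum_iO_i\prod_{h<i}S_h\prod_{h>i}P_h\label{eq:tel1}\\
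 &=\sum_iO_i\prod_{h\ne i}S_h+\sum_{i<j}O_iO_j\prod_{h<j,\,h\ne i}S_h\prod_{h>j}P_h .\label{eq:tel2}
\end{align}
Apply these operators to $f$ and evaluate at zero. In each term, the product of $S$'s and $P$'s turns $f$ into an average of translates of functions $\tilde f$. Its derivatives of orders $1$ to $2s+2$ are thus bounded by $A$. By (\ref{eq:odd}), the sum (\ref{eq:tel1}) is at most $A\Lambda$ in absolute value.

If $f$ is even, so is $\prod_{h\ne i}S_hf$, and $O_i$ of an even function vanishes at zero. The first sum in (\ref{eq:tel2}) is then zero. Using (\ref{eq:odd}) twice bounds the second sum by $A\Lambda^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Put $F_\sigma(x)=\sigma\log\sum_je^{x_j/\sigma}$. For $\nu=1$,
\[
 P(T(x)\le t)=\exp\Bigl(-\sum_je^{(x_j-t)/\sigma}\Bigr)=\exp\bigl(-e^{(F_\sigma(x)-t)/\sigma}\bigr).
\]
So $T(x)/\sigma$ is a Gumbel variable shifted by $F_\sigma(x)/\sigma$. Let $I$ be a random index with $P(I=j)$ proportional to $e^{x_j/\sigma}$. Then $D_{v_1}\cdots D_{v_r}F_\sigma/\sigma$ is the joint cumulant of $v_{1,I}/\sigma,\dots,v_{r,I}/\sigma$. In the norm $\|\cdot\|_\infty$, this gives
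\begin{equation}\label{eq:soft}
 |F_\sigma|_r\le C_r\,\sigma^{1-r},\qquad r\ge1 .
\end{equation}
All derivatives of the Gumbel density are integrable, so the chain rule gives (\ref{eq:smooth}). For $\nu=2$, apply this to $(x,-x)\in\R^{2d}$, and note that $F_\sigma(x,-x)$ is even.

For (b), an $r$-th derivative of the measure $N_d(x,\sigma^2I)$ involves only the span of $v_1,\dots,v_r$. Its total variation is therefore at most $C_r\prod_i(\|v_i\|_2/\sigma)$. Taking the image under $t$ does not increase total variation, and it creates no atoms.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
Fix $\tau>0$ and put $D=\log2d$. Replace $M(x)$ by $F(x)=F_{\tau g/D}(x)$, or by $F_{\tau g/D}(x,-x)$ in the two-sided case. This changes $M/g$ by at most $\tau$. By (\ref{eq:soft}), the function $h(x,x')=\Psi(F(x)/g,F(x')/g)$ has $|h|_2\le C_\tau D/g^2$ and $|h|_3\le C_\tau D^2/g^3$ in the maximum norm. Its Taylor remainder after degree two is at most
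\[
 C_\tau\min\bigl(D\|u\|_\infty^2/g^2,\ D^2\|u\|_\infty^3/g^3\bigr)\le C_\tau D^{p_0-1}\|u\|_\infty^{p_0}/g^{p_0}.
\]
One at a time, replace each summand of $(S,S')$ by two independent copies of it, each divided by $\sqrt2$. The first two moments are preserved, so $Eh$ changes by $O(\omega_n)$ in total. The sum of the $p_0$-th moments of the summands is multiplied by $2^{1-p_0/2}<1$. Repeating this round indefinitely thus costs $O(\omega_n)$ altogether. For fixed $n$, the resulting sums converge in law to $(W,W')$ by the central limit theorem. Now let $n\to\infty$, and then $\tau\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Assume that $E\|X-\mu\|^p<\infty$, and give $(\R^d)^N$ the norm $\sum_l\|v_l\|$. The conditional coverage given $V=(V_l)_l=v$ is
\[
 f(v)=\int\psi\ d\Bigl(\bigotimes_b\kappa_{R_b(v)}\Bigr),\qquad R_b(v)=\sum_l\chi_b(l)v_l,
\]
where $\psi:\R^N\to[0,1]$ is the indicator of coverage averaged over $K$. Each linear map $R_b$ has norm at most one. By (\ref{eq:smooth}) and Leibniz's rule, $|f|_r$ is bounded in terms of $r$, $N$ and $A_1,\dots,A_r$. If $T$ is even, so is $f$.

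Let $s=\lceil p\rceil-1$, and split each block into the segments of Lemma~\ref{lem:weights}(a). For a segment $I$ of block $l$, let $U$ be the vector with $\sum_{i\in I}c_i(X_{l,i}-\mu)$ in slot $l$ and zero elsewhere. These vectors are independent, and their sum is $V$. Each has mean zero, and by (\ref{eq:scaling}) its odd cumulants of orders $3$ to $s$ vanish. Every partition of a set of odd size has a part of odd size, so its odd moments up to order $s$ vanish too. By H\"older's inequality and Lemma~\ref{lem:weights}(b),
\begin{equation}\label{eq:Lambda}
 \Lambda\le\ell_s^{\,p-1}N\sum_i|c_i|^p\,E\|X-\mu\|^p\le Cn^{1-p/2}E\|X-\mu\|^p .
\end{equation}
After the segments are multiplied by independent fair signs, the $N$ slots are independent and symmetric. There are no ties, since $\kappa_x$ has no atoms. Lemma~\ref{lem:exact} gives $Ef(\sum\varepsilon_iU_i)=1-\alpha$, and Lemma~\ref{lem:flip} gives both bounds. Finally, (\ref{eq:cover}) follows from Lemma~\ref{lem:smooth}(a).
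\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eff}]
Put $\gamma=1-\alpha$ and $\delta=\epsilon/10$. The variable $M(Z)$ is a Lipschitz function of a standard normal vector, with constant $\max_j\Sigma_{jj}^{1/2}\le2g$. By the Gaussian isoperimetric inequality, raising $t$ by $h$ raises $\Phi^{-1}(P(M(Z)\le t))$ by at least $h/(2g)$, where $\Phi$ is the standard normal distribution function. So there is $\tau=\tau(\alpha,\epsilon)>0$ with
\[
 P(M(Z)\le z-\delta g)\le\gamma-4\tau,\qquad P(M(Z)\le z+\delta g)\ge\gamma+4\tau .
\]
By Lemma~\ref{lem:weights}(c), choose $q$ so that $\rho-1\le\sqrt{\rho^2-1}\le\delta\min(\tau,\delta)$ for large $n$. Markov's inequality then gives
\[
 P(M(\rho Z)\le z-2\delta g)\le\gamma-3\tau,\qquad P(M(\rho Z)\le z+2\delta g)\ge\gamma+3\tau .
\]
Choose an admissible $N$ with $1/(N-1)\le\delta\tau^2/2$. Then $|K/(N-1)-\gamma|<\tau$.

For $b\ne b'$, the vectors $R_b$ and $R_{b'}$ are uncorrelated, because all blocks have the same weights and the characters are orthogonal. Their Gaussian counterparts are independent copies of $\rho Z$. Let $\psi:\R\to[0,1]$ be a smooth step that equals $1$ below $z/g+2\delta$ and $0$ above $z/g+3\delta$. By Lemmas~\ref{lem:weights}(b) and~\ref{lem:gauss}, the average of $\psi(M(R_b)/g)$ over $b\ne0$ has mean at least $\gamma+3\tau-o(1)$ and variance at most $1/(N-1)+o(1)$. By Chebyshev's inequality, it exceeds $\gamma+\tau$ with probability at least $1-\delta$ for large $n$. On this event, the $K$-th smallest $M(R_b)$ is at most $z+3\delta g$. A step from $z/g-3\delta$ to $z/g-2\delta$ shows in the same way that it is at least $z-3\delta g$ with probability at least $1-\delta$.

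Next, $\sqrt n(\hat\mu-\bar X)$ is a weighted sum of the $X_i-\mu$ with coefficients $c_i-n^{-1/2}$, where $c_i$ is read as zero for unused observations. Since $N\sum_ic_i=\sqrt n$, the squares of these coefficients sum to $\rho^2-1$. By Lemma~\ref{lem:gauss} and Markov's inequality, $\sqrt n\|\hat\mu-\bar X\|_\infty\le2\delta g$ with probability at least $1-2\delta$ for large $n$.

Finally, at most $2dN$ Gumbel variables are used, and $P(|\Gamma|>t)\le2e^{-t}$. With probability at least $1-\delta$, all of them satisfy $\sigma|\Gamma|\le\sigma\log(4dN/\delta)$. This is at most $\delta g$ if $\eta$ is small in terms of $N$ and $\delta$. The jitter enters an endpoint once directly and once through $\hat t$. Hence, with probability at least $1-5\delta$, every endpoint is within $7\delta g/\sqrt n$ of the oracle endpoint.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nojitter}]
By equivariance, take $\mu=0$ and $\Sigma=1$. Constants may depend on $p,q,N,B$. Let $f_0(v)$, $v\in\R^N$, be the indicator of coverage when $V=v$. For the proof only, put $f(v)=Ef_0(v+\delta\zeta)$, with $\delta=n^{-2p}$ and $\zeta\sim N_N(0,I)$. This function is even if $\nu=2$. We use the segments $U_i$ from the proof of Theorem~\ref{thm:cover}. The vector $\sum\varepsilon_iU_i+\delta\zeta$ has a density, which excludes ties, and its components are independent and symmetric. So $Ef(\sum\varepsilon_iU_i)=1-\alpha$ by Lemma~\ref{lem:exact}.

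We first check the smoothness assumption of Lemma~\ref{lem:flip}. Fix signs for the segments and delete at most two segments. Let $h_l$ be the density of the remaining sum in block $l$ plus $\delta\zeta_l$. Since the blocks are independent, it suffices to prove
\begin{equation}\label{eq:dens}
 \|h_l^{(r)}\|_{L^1}\le C_r\qquad\text{for each fixed }r .
\end{equation}
Split the block into its first $\lfloor L/2\rfloor$ copies of $a^{(k)}$ and the rest. Let $\varphi_1,\varphi_2$ be the characteristic functions of the two partial sums. By Lemma~\ref{lem:weights}(d), for large $n$ and each $j\le J$, both parts retain at least $m/(4J)$ terms with $w_i=1+2^{-j}$.

Let $D=X_1-X_2$. Since $E(D^2)=2$ and $E|D|^p\le2^pB$, we have $E(D^2;1\le|D|\le\beta_0)\ge1/2$ for a constant $\beta_0\ge1$. With $\beta=2\beta_0^2$, the event $\mathcal E=\{1\le|D|\le\beta\}$ has probability at least $1/\beta$. Write $[x]$ for the distance from $x$ to the nearest integer, and $c_i=\lambda w_i$, where $\lambda\asymp n^{-1/2}$. From $\cos2\pi x\le1-8[x]^2$ we get, for $i=1,2$ and $y=\lambda t/(2\pi)$,
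\[
 |\varphi_i(t)|^2\le\exp\Bigl(-\frac{2m}{J}\,E\sum_{j=1}^J\bigl[(1+2^{-j})yD\bigr]^2\Bigr).
\]

If $|y|\le1/(3\beta)$, each bracket is at least $|y|$ on $\mathcal E$, and so $|\varphi_i(t)|^2\le e^{-ct^2}$. Now let $1/(3\beta)<|y|\le2^{J-1}/\beta$. On $\mathcal E$, take the smallest $j\ge1$ with $2^{-j-1}|yD|\le1/2$. Then $j\le J-1$ and $2^{-j-1}|yD|\ge1/(12\beta)$. This number is the difference between the arguments of the $j$-th and $(j+1)$-th brackets, so one of these brackets is at least $1/(24\beta)$. Hence $|\varphi_i(t)|^2\le e^{-cn/J}$.

These two ranges cover $|t|\le n/\delta$ for large $n$, because $2^J$ grows faster than any power of $n$. For $|t|>n/\delta$ we use the Gaussian factor. It follows that, for each fixed $r$,
\begin{equation}\label{eq:fourier}
 \int(1+|t|)^{2r+2}\bigl(|\varphi_1(t)|^2+|\varphi_2(t)|^2\bigr)e^{-\delta^2t^2}\,dt\le C_r .
\end{equation}
The Fourier transform of $h_l$ is $\varphi=\varphi_1\varphi_2e^{-\delta^2t^2/2}$. The partial sums have bounded variances, so $|\varphi_i'|\le C$ and
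\[
 |\varphi|+|\varphi'|\le C(1+|t|)(|\varphi_1|+|\varphi_2|)e^{-\delta^2t^2/2}.
\]
By the Cauchy--Schwarz inequality and Plancherel's theorem, $\|h\|_{L^1}\le C(\|\hat h\|_{L^2}+\|\hat h'\|_{L^2})$. Applying this to $h_l^{(r)}$ and using (\ref{eq:fourier}) proves (\ref{eq:dens}). Lemma~\ref{lem:flip} and (\ref{eq:Lambda}) now give
\[
 |Ef(V)-(1-\alpha)|\le Cn^{-\nu(p-2)/2}.
\]

It remains to remove $\zeta$. The value of $f_0$ is determined by the signs of the linear forms $R_b\pm R_0$, $b\ne0$. Their coefficients lie in $\{0,\pm2\}$ and are not all zero. If $f_0(V)\ne f_0(V+\delta\zeta)$ and $\|\zeta\|_\infty\le n$, then one of these forms has absolute value at most $2N\delta n$ at $V+\delta\zeta$. The components of $V+\delta\zeta$ are independent, and they have bounded densities by (\ref{eq:dens}) with $r=1$. Therefore
\[
 |Ef_0(V)-Ef(V)|\le C\delta n+Ce^{-n^2/2}\le Cn^{-(p-2)}.\qedhere
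\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We use only distributions with all coordinates equal, and treat the observations as real numbers. Let $\psi\in[0,1]$ be the conditional probability that $0\in\cC$ given the data. Let $\tau\ge1$ be a constant chosen below. Define $\pi_j(u)=E\psi$ when $j$ observations, in uniformly random positions, equal $-\tau\sqrt n$ and the others are independent $N(u/\sqrt n,1)$. Let $H_r$ be the $r$-th Hermite polynomial. Differentiating the Gaussian likelihood gives
\begin{equation}\label{eq:pi}
 |\pi_j^{(r)}(u)|\le E|H_r(N(0,1))|\le\sqrt{r!}\qquad\text{for all }j,r,u .
\end{equation}
It also gives $\pi_0^{(\nu)}(0)=E[\psi H_\nu(\sqrt n\bar X)]$ under standard normal sampling.

Let $\psi_*$ be the indicator that the oracle intervals contain zero, and let $\phi$ be the standard normal density. Then $E[\psi_*H_\nu(\sqrt n\bar X)]$ equals $-\phi(z)$ for $\nu=1$ and $-2z\phi(z)$ for $\nu=2$. Both are nonzero. Efficiency implies $E|\psi-\psi_*|\le C\epsilon$, so replacing $\psi_*$ by $\psi$ changes this expectation by at most $C\sqrt\epsilon$, by the Cauchy--Schwarz inequality. For small $\epsilon$ we conclude that $|\pi_0^{(\nu)}(0)|\ge c_\alpha>0$. The function $\pi_0$ does not depend on $\tau$.

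For $0\le\lambda\le1$, consider
\[
 Q_\lambda=\frac{n}{n+\lambda}\,N\Bigl(\frac{\tau\lambda}{\sqrt n},1\Bigr)+\frac{\lambda}{n+\lambda}\,\delta_{-\tau\sqrt n},
\]
where $\delta_x$ is the point mass at $x$. This distribution has mean zero and variance at least one. Conditioning on the number of observations equal to $-\tau\sqrt n$ shows that the coverage error under $Q_\lambda$ is $(1+\lambda/n)^{-n}|G(\lambda)|\ge e^{-1}|G(\lambda)|$, where
\[
 G(\lambda)=\sum_{j=0}^n\binom nj\frac{\lambda^j}{n^j}\bigl\{\pi_j(\tau\lambda)-(1-\alpha)\bigr\}.
\]
By (\ref{eq:pi}) and $\binom njn^{-j}\le1/j!$,
\[
 |G^{(\nu)}(0)-\tau^\nu\pi_0^{(\nu)}(0)|\le C\tau^{\nu-1},\qquad\sup_{[0,1]}|G^{(\nu+1)}|\le C\tau^{\nu+1},
\]
with an absolute constant $C$. Choose $\tau=\tau(\alpha)$ so that $|G^{(\nu)}(0)|\ge1$. For all $h$ below a constant depending on $\alpha$, the $\nu$-th forward difference of $G$ at zero with step $h$ then has absolute value at least $h^\nu/2$. So $|G(\lambda)|\ge h^\nu/8$ for some $\lambda\in\{0,h,2h\}$.

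The $p$-th absolute moment of $Q_\lambda$ is at most $E|N(0,1)|^p+o(1)+\lambda\tau^pn^{p/2-1}$. Take $h=c'n^{1-p/2}$ with $c'=(B-E|N(0,1)|^p)/(4\tau^p)$. For large $n$, all three distributions belong to $\cP$, and one of them has coverage error at least $h^\nu/(8e)$.
\end{proof}

\section*{References}
\small
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Beran, R. (1987). Prepivoting to reduce level error of confidence sets. \emph{Biometrika} 74, 457--468.

Brown, L. D., Cai, T. T. and DasGupta, A. (2002). Confidence intervals for a binomial proportion and asymptotic expansions. \emph{Ann. Statist.} 30, 160--201.

Canay, I. A., Romano, J. P. and Shaikh, A. M. (2017). Randomization tests under an approximate symmetry assumption. \emph{Econometrica} 85, 1013--1030.

Chatterjee, S. (2005). A simple invariance theorem. arXiv:math/0508213.

Chernozhukov, V., Chetverikov, D. and Kato, K. (2013). Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors. \emph{Ann. Statist.} 41, 2786--2819.

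Chernozhukov, V., Chetverikov, D., Kato, K. and Koike, Y. (2022). Improved central limit theorem and bootstrap approximations in high dimensions. \emph{Ann. Statist.} 50, 2562--2586.

Chernozhukov, V., Chetverikov, D., Kato, K. and Koike, Y. (2026). Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474.

Decrouez, G. and Hall, P. (2014). Split sample methods for constructing confidence intervals for binomial and Poisson parameters. \emph{J. R. Stat. Soc. B} 76, 949--975.

Deng, H. and Zhang, C.-H. (2020). Beyond Gaussian approximation: bootstrap for maxima of sums of independent random vectors. \emph{Ann. Statist.} 48, 3643--3671.

Fang, X. and Koike, Y. (2021). High-dimensional central limit theorems by Stein's method. \emph{Ann. Appl. Probab.} 31, 1660--1686.

Hall, P. (1992). \emph{The Bootstrap and Edgeworth Expansion}. Springer, New York.

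Hall, P. and Jing, B.-Y. (1995). Uniform coverage bounds for confidence intervals and Berry--Esseen theorems for Edgeworth expansion. \emph{Ann. Statist.} 23, 363--375.

Hartigan, J. A. (1969). Using subsample values as typical values. \emph{J. Amer. Statist. Assoc.} 64, 1303--1317.

Klartag, B. and Sodin, S. (2012). Variations on the Berry--Esseen theorem. \emph{Theory Probab. Appl.} 56, 403--419.

Koike, Y. (2024). High-dimensional bootstrap and asymptotic expansion. arXiv:2404.05006.

Koning, N. W. and Hemerik, J. (2024). More efficient exact group invariance testing: using a representative subgroup. \emph{Biometrika} 111, 441--458.

Kuchibhotla, A. K., Balakrishnan, S. and Wasserman, L. (2024). The HulC: confidence regions from convex hulls. \emph{J. R. Stat. Soc. B} 86, 586--622.

Lopes, M. E. and Masini, R. (2026). High-dimensional Gaussian and bootstrap approximation: near $1/\sqrt n$ rates with general covariance. arXiv:2611.17923.

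McCarthy, P. J. (1969). Pseudo-replication: half samples. \emph{Rev. Int. Statist. Inst.} 37, 239--264.

Shimodaira, H. (2014). Higher-order accuracy of multiscale-double bootstrap for testing regions. \emph{J. Multivariate Anal.} 130, 208--223.

Suzuki, M. (1990). Fractal decomposition of exponential operators with applications to many-body theories and Monte Carlo simulations. \emph{Phys. Lett. A} 146, 319--323.

Yoshida, H. (1990). Construction of higher order symplectic integrators. \emph{Phys. Lett. A} 150, 262--268.

Yu, B. (1994). Rates of convergence for empirical processes of stationary mixing sequences. \emph{Ann. Probab.} 22, 94--116.

Zhilova, M. (2020). Nonclassical Berry--Esseen inequalities and accuracy of the bootstrap. \emph{Ann. Statist.} 48, 1922--1939.

\end{document}
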